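\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\QMA}{\textsc{QMA}}
\newcommand{\NP}{\textsc{NP}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pth}{\mathrm{path}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\reg}[1]{\mathsf{#1}}
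\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Succinct Arguments for QMA from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A succinct argument lets a verifier check a statement with communication that does not grow with the length of the witness. For QMA, such arguments are known from collapsing hash functions and in the quantum random oracle model. From one-way functions they were known only under the quantum PCP conjecture.

We remove the conjecture. If quantum-secure one-way functions exist, or merely succinct quantum state commitments, then every problem in QMA has a three-message succinct argument with negligible error and an efficient prover. The verifier sends one random classical string, and its only quantum operations are single-qubit measurements. Alternatively, the verifier can send a fixed polynomial number of BB84 states in advance, after which the protocol is classical. In the quantum random oracle model this yields, with no further assumption, a succinct argument that consists of the same short set-up and a single classical message.

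Our main tool is a transfer theorem for quantum Merkle trees. An inequality between the acceptance operators of efficient tests that holds when the verifier possesses the leaves also holds, up to negligible error, when the verifier possesses only the root.
\end{abstract}

\tableofcontents

\section{Introduction}

Kilian~\cite{Kil92} combined the PCP theorem with collision-resistant hashing to verify any $\NP$ statement using far fewer bits than a witness contains. Gunn, Ju, Ma and Zhandry~\cite{GJMZ23} discovered that collision resistance is unnecessary when messages may be quantum: one-way functions suffice, and so do pseudorandom unitaries. Their protocol needs a PCP, so it extends to $\QMA$ only if the quantum PCP conjecture holds.

Sun and Vidick~\cite{SV26b} constructed an interactive substitute for a quantum PCP. They asked whether it can be compiled into a succinct or non-interactive scheme, and whether private coins and the verifier's quantum messages can be avoided. Succinct arguments for $\QMA$ have since been obtained in the quantum random oracle model (QROM) by Chiesa and Hu~\cite{CH26}, and from collapsing hash functions by Bartusek and Malavolta~\cite{BM26}. Both works use hash functions that are at least collision resistant, a property which is not believed to follow from one-wayness~\cite{Sim98}. Does verifying a quantum witness succinctly require a stronger assumption than the one used in~\cite{GJMZ23} for classical witnesses?

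In this work we show that it does not.

\subsection{Results}

Let $\lambda$ be the security parameter. A \emph{succinct commitment} is a procedure that binds a sender to a quantum state by handing over half as many qubits as the state contains (Definition~\ref{def:com}). This is the primitive of~\cite{GJMZ23}. It follows from quantum-secure one-way functions and also from pseudorandom unitaries. Security is always against polynomial-size quantum circuits with quantum advice.

\begin{theorem}[Main result, informal]\label{thm:main-inf}
If succinct commitments exist, then every problem in $\QMA$ has a three-message argument with negligible completeness and soundness errors. On input $x$, the communication is $p(\lambda)$ and the verifier's time is $|x|\cdot p(\lambda)$, for a polynomial $p$ that does not depend on the problem. The verifier's message is a uniformly random string, and its only quantum operations are single-qubit $X$ and $Z$ measurements. The prover is efficient given copies of a witness.
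\end{theorem}

All of the quantum communication can be moved to a short set-up phase that does not depend on the statement.

\begin{theorem}[Classical communication, informal]\label{thm:bb84-inf}
Let the verifier first send $p(\lambda)$ BB84 states and keep their classical description. Then:
\begin{enumerate}
\item If succinct commitments exist, any $\QMA$ statement can afterwards be proved with three classical messages of length $p(\lambda)$.
\item In the QROM, with no further assumption, one classical message of length $p(\lambda)$ suffices.
\end{enumerate}
In both cases the verifier is classical after the set-up, and the prover may choose the statement after receiving the states.
\end{theorem}

The formal statements are in Section~\ref{sec:final}. We add three comments. First, the main improvement over~\cite{BM26} is the assumption, which now matches the one used for $\NP$ in~\cite{GJMZ23}. Second, the commitment is used as a black box. This is why the same proof gives the statement in the QROM. Third, the set-up in Theorem~\ref{thm:bb84-inf} serves one proof and one designated verifier.

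\subsection{Proof ideas}

\subsubsection{Opening a witness in either basis}

It suffices to verify that a single state satisfies one classical predicate when measured in the $X$ basis, and another when measured in the $Z$ basis. As in~\cite{SV26b}, the witness is protected by a CSS code, the prover performs the measurement, and a PCP of proximity (PCPP) certifies the predicate. The difficulty is that the prover must learn the outcomes without being able to change them. Sun and Vidick achieve this by returning the witness in many small blocks and using a locally testable code.

We instead encode each qubit in the four-qubit Bacon--Shor code~\cite{Bac06}. Call the four shares $0,X,Z,P$. The logical operators are
\begin{equation}\label{eq:bs}
\bar Z=Z_0Z_Z=Z_XZ_P\;,\qquad \bar X=X_0X_X=X_ZX_P\;.
\end{equation}
The prover hands over shares $0$, $X$ and $Z$. To measure in basis $Z$, the verifier returns share $X$. Both parties can now read $\bar Z$, and the verifier's copy is out of the prover's reach. The $X$ basis is symmetric. In the actual protocol, to hand over a share means to send the root of a quantum Merkle tree~\cite{CM24,GJMZ23} for it.

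\subsubsection{Transferring operator inequalities}

Without a random oracle there is no database from which the committed state could be read. We therefore reason about operators. Binding says that the commitment isometry $V$ satisfies the Knill--Laflamme conditions against efficient errors. For every efficient $B$ on the sender's side, $V^\dagger BV$ is close in operator norm to what it would be if the receiver held the message in the clear.

Now consider a circuit that opens and closes the commitment many times. We show that the norm of the contribution made by these openings is a continuous function of a Gram matrix whose blocks all have the form $V^\dagger BV$. After amplification, it follows that the largest acceptance probability of the circuit cannot drop when the commitment is idealized. A hybrid argument over the nodes of the tree then gives the transfer theorem (Theorem~\ref{thm:transfer}).

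\subsubsection{Handling the returned commitment}

A tree cannot be idealized in an experiment in which its root is returned to the prover. Since each of the shares $X$ and $Z$ is returned in one branch, no single ideal world covers the whole protocol.

We connect three ideal worlds by means of two efficient extractors, one per basis, which use local openings only. In the first world, where shares $0$ and $Z$ are idealized, a successful prover makes the $Z$ extractor output a good string. The second world gives the same conclusion for $X$. In the third world all three shares are idealized and nothing is returned. There, on a NO instance, the two extractors cannot both succeed. Each conclusion is an operator inequality, so all three transfer to the real world, where they can be added.

The extractors must query the prover many times without degrading it. We run them as a Hamiltonian evolution in which the prover's rejection operator has a large coefficient. Conservation of energy then keeps the rejection probability small.

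\subsubsection{Weakening the verifier}

These steps give a five-message argument whose verifier is a small quantum circuit. We then let the prover hold the history state of that interaction. The verifier tests one step of the history, which takes only single-qubit measurements and a classical challenge. Parallel repetition makes the error negligible. Teleportation turns the prover's messages into classical strings, to which the Fiat--Shamir transformation applies.

\subsection{Related work}

Succinct arguments for $\QMA$ with a fully classical verifier are known from public-key assumptions~\cite{BKL22,MNZ24,BLM26}. The protocol of~\cite{BM26} has $\poly(\lambda)$ rounds and makes non-black-box use of a collapsing hash function. That of~\cite{CH26} is interactive and sends quantum messages in both directions. Its soundness holds against all query-bounded provers, whereas our QROM theorem concerns provers of polynomial size.

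A recent preprint~\cite{CVS26} gives publicly verifiable one-message classical arguments for $\QMA$ in the QROM, with no set-up. To our knowledge these are not succinct, so that result and Theorem~\ref{thm:bb84-inf} are incomparable. Spooner and Tromanhauser~\cite{ST26} give evidence against generic Fiat--Shamir compilers for quantum first messages. Our set-up avoids this obstacle by making the first message classical.

Several of our ingredients are borrowed. The trees and the notion of binding come from~\cite{GJMZ23}, whose analysis also shows that binding survives oracle access to the commitment. Our extractor plays the role of the state repair procedure of~\cite{CMSZ21}. Two-basis forms of $\QMA$ appear in~\cite{BL08,MN25,BMVZ25}; we prove the variant we need. The underlying information-theoretic protocol is a quantum interactive oracle proof~\cite{SV26a,SV26b}, and we make no claim of novelty for it as such. Compression to three messages goes back to~\cite{KW00,MW05}. It was extended to arguments in~\cite{BQSY24}, from which we also take the proof of parallel repetition. Checking history states by single-qubit measurements is from~\cite{FHM18}, and teleportation into a set-up is used in~\cite{CVZ20,MY22}.

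\subsection{Open problems}

Can the set-up be removed from the non-interactive argument, or made reusable, without losing succinctness? Do ordinary, non-succinct quantum commitments already imply succinct arguments? Can the prover make do with one copy of the witness? Finally, we remove the verifier's quantum messages only under computational soundness. We do not settle the information-theoretic version of that question, posed in~\cite{SV26b}.

\paragraph{Organization of the paper.} Sections~\ref{sec:prelim} to~\ref{sec:form} give background, notation and definitions. Section~\ref{sec:qma} derives the two-basis form of $\QMA$. Sections~\ref{sec:transfer} and~\ref{sec:extract} contain the transfer theorem and the extractor, which are combined in Section~\ref{sec:five}. Section~\ref{sec:three} weakens the verifier, and Section~\ref{sec:final} proves the main theorems.

\section{Preliminaries}\label{sec:prelim}

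\subsection{Circuits and operators}

Adversarial circuits consist of arbitrary two-qubit gates and may start in an arbitrary state. \emph{Efficient} means of size polynomial in $\lambda$. We write $\negl$ for a negligible function that depends on the size bounds in force but not on the particular circuit. Statements are made for large enough $\lambda$.

A circuit with ancillas initialized to $\ket0$, one of which carries the output, has an \emph{acceptance operator} $0\le A\le I$ on its input registers. A contraction $B$ is efficient if $B=\bra0U\ket0$ for an efficient circuit $U$, where the bra and ket refer to ancillas.

\begin{fact}[\cite{MW05}]\label{fact:mw}
For $a\in[0,1]$ and $\eta>0$ there are a function $f$ and a procedure with the following properties. We have $f\le0.01$ on $[0,a]$ and $f\ge0.81$ on $[a+\eta,1]$. Given a circuit with acceptance operator $A$, the procedure runs the circuit and its inverse $O(\eta^{-2})$ times, otherwise applies efficient gates to ancillas only, and has acceptance operator $f(A)$.
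\end{fact}

\begin{fact}[Uniform singular value amplification, \cite{GSLW19}]\label{fact:sva}
Let $B$ be a contraction implemented by a circuit of size $s$, with $\|B\|\le\beta$, and let $0<\eta<1/2$. Some contraction within distance $\eta$ of $(1-\eta)B/\beta$ is implemented by a circuit of size $\poly(s,1/\beta,1/\eta)$ that acts on the same registers and on ancillas.
\end{fact}

We also use the inequality $\|\sqrt A-\sqrt B\|\le\|A-B\|^{1/2}$ for $A,B\ge0$.

\subsection{Succinct commitments}

\begin{definition}[Succinct commitment, \cite{GJMZ23}]\label{def:com}
A succinct commitment is a uniform family of efficient circuits $\Com$ made of NOT, CNOT, Toffoli and Hadamard gates. The circuit acts on ancillas and on a message register $\reg M$ of $2\kappa$ qubits, where $\lambda\le\kappa\le\poly(\lambda)$. Its output is divided into a register $\reg K$ of $\kappa$ qubits and a register $\reg D$. Let $V:\reg M\to\reg{KD}$ be the resulting isometry.

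We require \emph{binding}: an efficient adversary that chooses a state on $\reg M$ and a side register $\reg R$, and then receives $\reg{DR}$, has negligible advantage in deciding whether $\reg M$ was replaced by $\ket0$ before $V$ was applied.
\end{definition}

The sender commits by sending $\reg K$ and opens by sending $\reg D$. The receiver applies $\Com^\dagger$, and the opening is \emph{valid} if the ancillas are found to be zero.

One-way functions give a pseudorandom generator $\mathrm{PRG}:\{0,1\}^\lambda\to\{0,1\}^{4\lambda}$~\cite{HILL99}. The reduction tolerates quantum advice, using a fresh copy for each call. Following~\cite{GJMZ23}, take $\kappa=\lambda$ and
\begin{equation}\label{eq:prg}
V\ket\psi=2^{-\lambda/2}\sum_k\ket k_{\reg K}\otimes X(a_k)Z(b_k)\ket\psi\;,\qquad (a_k,b_k)=\mathrm{PRG}(k)\;.
\end{equation}
This is binding, because with a truly random pad the message qubits in $\reg D$ would be maximally mixed.

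\begin{remark}
The gate set is not a restriction. The schemes of~\cite{GJMZ23} commit to $4\lambda$ qubits using $\lambda$ qubits. Approximate such a scheme to error $2^{-\lambda}$ by Hadamard and controlled-phase gates, and make the circuit real with one extra qubit as in~\cite{Aha03}. Place that qubit in $\reg K$ and pad $\reg K$ to $2\lambda$ qubits. The sender's view is then an equal mixture of its views under the scheme and under its complex conjugate, both of which are binding.
\end{remark}

Let $\reg F$ be one additional qubit. The \emph{ideal} commitment is the isometry
\[
V':\reg M\to\reg{MKDF}\;,\qquad V'\ket\phi=\ket\phi_{\reg M}\ket\omega\;,\qquad \ket\omega=(V\ket0)_{\reg{KD}}\ket0_{\reg F}\;.
\]

\begin{lemma}\label{lem:kl}
For every efficient contraction $B$ on $\reg{DR}$, $\ \|V^\dagger BV-V'^\dagger BV'\|\le\negl$.
\end{lemma}
\begin{proof}
If $A$ is the acceptance operator of an efficient circuit on $\reg{DR}$, then $\bra\phi(V^\dagger AV-V'^\dagger AV')\ket\phi$ is the advantage of a binding adversary with initial state $\ket\phi$. Since $\ket\phi$ is arbitrary, the claim holds for $A$. Apply this to the two Hadamard tests for $B$, whose acceptance operators are $(I+\mathrm{Re}\,B)/2$ and $(I+\mathrm{Im}\,B)/2$.
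\end{proof}

\subsection{Quantum Reed--Solomon codes}\label{sec:rs}

Let $q=2^m\ge8$, and identify $\F_q$ with $\F_2^m$ through a self-dual basis. Let $C\subseteq\F_q^q$ consist of the evaluations of polynomials of degree less than $3q/4$. It has distance greater than $q/4$ and is efficiently decodable up to $q/8$ errors. Distances count $\F_q$-symbols. Its dual $C^\perp\subseteq C$ consists of the polynomials of degree less than $q/4$.

The CSS code with stabilizers $X(c),Z(c)$ for $c\in C^\perp$ encodes $mq/2$ qubits and has an efficient encoder $\mathrm{Enc}$. For $W\in\{X,Z\}$ the logical operators give an efficient linear map $\Phi_W:C\to\F_2^{mq/2}$ with kernel $C^\perp$. Measuring $\mathrm{Enc}\ket\psi$ in basis $W$ yields $w\in C$, and $\Phi_W(w)$ is distributed as the outcome of measuring $\ket\psi$ in basis $W$.

Given sets $S_X,S_Z\subseteq\F_2^{mq/2}$, let $\Pi_W$ project onto the strings of $S_W$ in basis $W$. Define
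\[
\Good_W(r)=\{u\in\F_q^q:\ \mathrm{dist}(u,w)\le rq\text{ for some }w\in C\text{ with }\Phi_W(w)\in S_W\}\;.
\]

\begin{lemma}\label{lem:css}
Let $r<1/8$, and let $\Lambda_W$ project onto $\Good_W(r)$ in basis $W$. Then $\|\Lambda_X\Lambda_Z\|\le\|\Pi_X\Pi_Z\|$.
\end{lemma}
\begin{proof}
Both sets $\Good_W(r)$ are invariant under shifts by $C^\perp$, so both projectors commute with all stabilizers. They therefore preserve each syndrome space. Such a space is the image of $X(e)Z(f)\mathrm{Enc}$, where $e,f$ can be taken of minimum weight in their cosets modulo $C$. On it, a $Z$-basis outcome has the form $e+w$ with $w\in C$. If $e$ has weight more than $rq$, then $\Lambda_Z$ vanishes on the space. Otherwise $w$ is the only codeword within distance $rq$, and $\Lambda_Z$ acts as $\Pi_Z$ conjugated by $X(e)Z(f)\mathrm{Enc}$. The same holds for $\Lambda_X$ and $f$.
\end{proof}

\subsection{PCP of proximity}

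\begin{theorem}[\cite{BGH05,Mie09}]\label{thm:pcpp}
Let $\mathcal L$ be a polynomial-time language of pairs $(e,y)$ and let $\delta'>0$ be constant. There is a non-adaptive verifier that reads $e$, has oracle access to $y$ and to a proof $\pi$, tosses $O(\log(|e|+|y|))$ coins and runs in time $\poly(|e|,\log|y|)$, such that:
\begin{itemize}
\item If $(e,y)\in\mathcal L$, a proof that is always accepted can be computed in polynomial time.
\item If $y$ has relative distance more than $\delta'$ from every $y'$ with $(e,y')\in\mathcal L$, every proof is accepted with probability at most $1/2$.
\end{itemize}
\end{theorem}

\section{Notational Conventions}\label{sec:notation}

The letter $W$ denotes a basis in $\{X,Z\}$, and $W'$ denotes the other one. Registers are in sans serif font.

\begin{notation}[Trees]
In a complete binary tree, each node $v$ has a $\kappa$-qubit register $\reg K_v$, and each internal node has a register $\reg D_v$. To commit to data stored in the leaves, apply $V:\reg K_{v0}\reg K_{v1}\to\reg K_v\reg D_v$ at each internal node, from the bottom up. What remains is the root register and the registers $\reg D_v$.

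For a set $\mathcal I$ of leaves, $\pth(\mathcal I)$ is the set of internal nodes above some leaf of $\mathcal I$. The \emph{opening map} $\cO_{\mathcal I}$ applies $V^\dagger$ at the nodes of $\pth(\mathcal I)$, from the top down. Thus $\cO_{\mathcal I}\cO_{\mathcal I}^\dagger=I$, and $\cO_{\mathcal I}^\dagger\cO_{\mathcal I}$ projects onto valid openings. We use the same notation for a forest of such trees, always with polynomially many nodes.
\end{notation}

\begin{notation}[Query circuits]\label{not:query}
Fix a forest. The \emph{workspace} consists of all registers other than its roots, including the $\reg D_v$. A \emph{query} is a unitary
\begin{equation}\label{eq:query}
I+\cO_{\mathcal I}^\dagger(O-I)\cO_{\mathcal I}\;,
\end{equation}
where $O$ is an efficient unitary on the leaves in $\mathcal I$ and on the workspace other than $(\reg D_v)_{v\in\pth(\mathcal I)}$. It applies $O$ if the opening is valid and does nothing otherwise. A \emph{query circuit} is a polynomially long sequence of queries and of gates on the workspace.
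\end{notation}

A controlled query is again a query. A query circuit can therefore choose $\mathcal I$ at random from a polynomially long list.

\begin{notation}[Ideal world]
In the \emph{ideal world} the registers $\reg K_v$ of all nodes exist simultaneously, and each internal node has a further qubit $\reg F_v$. All of these are input registers, and only queries may touch them. In~\eqref{eq:query} the opening map is replaced by $\bigotimes_{v\in\pth(\mathcal I)}\bra\omega_{\reg K_v\reg D_v\reg F_v}$. If a query circuit has acceptance operator $A$, we write $A^{\id}$ for its acceptance operator in the ideal world.
\end{notation}

In the ideal world, the leaves are acted upon only by the unitaries $O$.

\section{Formulation}\label{sec:form}

\begin{definition}[Succinct argument]\label{def:arg}
A succinct argument for a promise problem is a protocol with common input $(1^\lambda,x)$ such that, for every polynomial $s$, all large enough $\lambda$ and all $x$ with $|x|\le s(\lambda)$:
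\begin{itemize}
\item \textnormal{Completeness:} If $x$ is a YES instance, a polynomial-time prover given polynomially many copies of a witness is accepted with probability $1-\negl$.
\item \textnormal{Soundness:} If $x$ is a NO instance, every prover of size $s(\lambda)$, with any initial state, is accepted with probability at most $\negl$.
\item \textnormal{Succinctness:} The communication is at most $p(\lambda)$ and the verifier's time is at most $|x|\cdot p(\lambda)$, where the polynomial $p$ depends neither on $s$ nor on the problem.
\end{itemize}
\end{definition}

We call a polynomial \emph{fixed} if, like $p$, it depends only on the commitment scheme.

\begin{definition}[Weak verifiers]
A verifier is \emph{measurement-only} if its messages are uniformly random strings and its only quantum operation is to measure each incoming qubit in the $X$ or $Z$ basis. The bases are sampled privately, before the interaction, from a distribution that depends on $x$ only through $|x|$.

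In a protocol with \emph{BB84 set-up}, the verifier first samples bases in this way and sends, for each of them, a uniformly random vector of that basis. It is classical from then on. Such a protocol is \emph{adaptively sound} if an efficient prover that chooses $x$, of the given length, after the set-up has negligible probability of making the verifier accept a NO instance.
\end{definition}

\section{QMA-Complete Problems}\label{sec:qma}

We start from Kitaev's construction~\cite{KSV02}, applied to an amplified verifier made of NOT, Toffoli and Hadamard gates~\cite{Aha03}. It maps an instance $x$ to a Hamiltonian $H$ and a number $b\ge1/\poly(|x|)$ with $b\le1$. The Hamiltonian is a real linear combination, with polynomially bounded coefficients, of polynomially many $O(1)$-local tensor products of $I,X,Z$. On NO instances $H\ge b$. On YES instances the history state has energy at most $b/16$, and it can be prepared efficiently from copies of a witness.

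\begin{lemma}\label{lem:two}
For every problem in $\QMA$ there are sets $S_X,S_Z\subseteq\{0,1\}^\ell$, with $\ell=\poly(|x|,\lambda)$, that are decidable in polynomial time given $(1^\lambda,x)$ and whose projectors $\Pi_X,\Pi_Z$ satisfy the following.
\begin{itemize}
\item On YES instances, one can efficiently prepare from copies of a witness a state on which each of $\Pi_X,\Pi_Z$ has expectation at least $1-2^{-\lambda}$.
\item On NO instances, $\|\Pi_X\Pi_Z\|\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Part I: making the Hamiltonian diagonal.}
Let $E$ be a real isometry from one qubit onto the two-qubit subspace orthogonal to $\ket{11}$ and $\ket{{-}{-}}$. This subspace consists of the vectors $(\alpha+\beta,\alpha,\beta,0)$. The three real vectors $E^\dagger\ket{00},E^\dagger\ket{01},E^\dagger\ket{10}$ are pairwise non-parallel, so their outer products span the real symmetric $2\times2$ matrices. Hence each of $I,X,Z$ equals $E^\dagger D_0E$ for a real diagonal $D_0$, with $D_0=I$ in the first case.

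Write $\mathbf E$ for $E$ applied to every qubit. We obtain $H=\mathbf E^\dagger D\mathbf E$, where $D$ is diagonal and $\|D\|\le d$ for some $1\le d\le\poly(|x|)$. Let $N$ be the sum of the projectors $\proj{11}$ over all pairs, and let $P$ be the tensor product of the projectors $I-\proj{{-}{-}}$. Let $F$ be the diagonal matrix $D+(64d^2/b)N$, with entries rounded efficiently to within $b/16$.

On a YES instance the encoded history state lies in the range of $P$ and has $F$-energy at most $b/4$. Consider a NO instance. Let $\ket\phi$ be a unit vector in the range of $P$, and let $t$ be the norm of its component orthogonal to the range of $\mathbf E$. On one pair, the compression of $\proj{11}$ to the range of $I-\proj{{-}{-}}$ has eigenvalue $0$ on the range of $E$ and $3/4$ on its complement. Thus $\bra\phi N\ket\phi\ge3t^2/4$. Moreover $\bra\phi D\ket\phi\ge b(1-t^2)-2dt-dt^2\ge b-4dt$. Therefore
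\[
\bra\phi F\ket\phi\ \ge\ b-4dt+\frac{48d^2}{b}t^2-\frac b{16}\ \ge\ b-\frac b{12}-\frac b{16}\ \ge\ \frac{3b}4\;.
\]

{\bf Part II: amplification.}
Take $c$ copies of the system. Let $S_X$ contain the strings in which no pair reads $11$, so that $\Pi_X=P^{\otimes c}$. Let $S_Z$ contain the strings for which the average of $F$ over the copies is at most $b/2$. Completeness follows from Hoeffding's inequality for a large enough polynomial $c$.

Let $f\ge1$ be a polynomial bound on $\|F-b/2\|$, and let $\beta=b/(8f^2)$. We have $\Pi_Z\le(e^{-\beta(F-b/2)})^{\otimes c}$, and $e^{-y}\le1-y+y^2$ for $|y|\le1$. So on a NO instance
\[
\|\Pi_X\Pi_Z\Pi_X\|\le\|Pe^{-\beta(F-b/2)}P\|^c\le\Big(1-\frac{\beta b}4+\beta^2f^2\Big)^c=\Big(1-\frac{b^2}{64f^2}\Big)^c\;.
\]
This is at most $1/4$ for a large enough polynomial $c$.
\end{proof}

\section{Transferring Operator Inequalities}\label{sec:transfer}

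We first treat one commitment. A \emph{call} is a unitary $I+V(O-I)V^\dagger$ on $\reg{KDR}$, where $O$ is any unitary on $\reg{MR}$.

\begin{lemma}\label{lem:single}
Consider a circuit that consists of polynomially many calls and efficient unitaries on $\reg{DR}$, and whose ancillas lie in $\reg R$. Let $A$ be its acceptance operator, and let $A'$ be the acceptance operator when $V'$ replaces $V$ in all calls. Then $\|A\|\le\|A'\|+\negl$.
\end{lemma}

\begin{proof}
Let $\eta$ be any inverse polynomial, and suppose that $\|A\|\ge\|A'\|+\eta$. We derive a contradiction for large $\lambda$. Primes denote objects defined with $V'$ in place of $V$.

{\bf Part I: amplification.}
Apply Fact~\ref{fact:mw} with $a=\|A'\|$. The inverse of a call is a call, so we obtain a circuit of the same type,
\[
U=U_NC_NU_{N-1}\cdots C_1U_0\;,\qquad C_t=I+V\Delta_tV^\dagger\;,\qquad\Delta_t=O_t-I\;,
\]
with $N$ polynomial. Let $P_0$ project onto zero ancillas and $P_1$ onto output $1$. Then $T=P_1UP_0$ satisfies $\|T\|\ge0.9$ and $\|T'\|\le0.1$.

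Let $T_\emptyset$ be obtained by deleting all calls. It acts only on $\reg{DR}$. When $\reg F$ is in state $\ket1$ the ideal calls act as the identity, so $\|T_\emptyset\|\le\|T'\|$. Hence
\begin{equation}\label{eq:gap}
\|T-T_\emptyset\|\ge0.8\;,\qquad\|T'-T_\emptyset\|\le0.2\;.
\end{equation}
We show that these two norms differ negligibly.

{\bf Part II: reduction to a Gram matrix.}
Put $R_t=U_{t-1}\cdots U_0$ and define
\[
S_t=R_t^\dagger V\;,\qquad L_t=R_{N+1}^\dagger P_1R_{N+1}S_t\;,\qquad M_t=P_0S_t\;,\qquad\tilde C_t=I+S_t\Delta_tS_t^\dagger\;.
\]
Then $U=R_{N+1}\tilde C_N\cdots\tilde C_1$. Expanding this product according to the first and last factors that contribute a term other than $I$ shows that $R_{N+1}^\dagger(T-T_\emptyset)$ equals
\begin{equation}\label{eq:expand}
Y=\sum_tL_t\Delta_tM_t^\dagger+\sum_{t>u}L_t\Delta_t\,S_t^\dagger\tilde C_{t-1}\cdots\tilde C_{u+1}S_u\,\Delta_uM_u^\dagger\;.
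\end{equation}

Let $\mathcal S$ be the block row formed by the $3N$ operators $S_t,L_t,M_t$, and let $\Gamma=\mathcal S^\dagger\mathcal S$. Take a polar decomposition $\mathcal S=J\sqrt\Gamma$, where $J$ is isometric on the range of $\sqrt\Gamma$. Let $\hat S_t,\hat L_t,\hat M_t$ be the block columns of $\sqrt\Gamma$, and let $\hat Y$ be the expression~\eqref{eq:expand} formed from them, including inside each $\tilde C_t$.

The middle factors $S_t^\dagger\tilde C_{t-1}\cdots\tilde C_{u+1}S_u$ depend only on the $\Delta$'s and on blocks of $\Gamma$, so the substitution leaves them unchanged. It follows that $Y=J\hat YJ^\dagger$. The ranges of $\hat Y$ and $\hat Y^\dagger$ lie in that of $\sqrt\Gamma$. Thus $\|T-T_\emptyset\|=\|\hat Y\|$, and likewise $\|T'-T_\emptyset\|=\|\hat Y'\|$.

{\bf Part III: continuity.}
Both $\Gamma$ and $\Gamma'$ act on the direct sum of $3N$ copies of $\reg{MR}$. Corresponding blocks have the form $V^\dagger BV$ and $V'^\dagger BV'$ for the same efficient contraction $B$ on $\reg{DR}$. By Lemma~\ref{lem:kl}, $\|\Gamma-\Gamma'\|$ is negligible, and hence so is $\xi=\|\sqrt\Gamma-\sqrt{\Gamma'}\|$.

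Corresponding block columns of $\sqrt\Gamma$ and $\sqrt{\Gamma'}$ are contractions that differ by at most $\xi$. Each $\hat S_t$ is an isometry, because $\hat S_t^\dagger\hat S_t=S_t^\dagger S_t=I$. So $I+\hat S_t\Delta_t\hat S_t^\dagger$ is unitary, and it is within $4\xi$ of its primed version, which is also unitary. Telescoping each term of~\eqref{eq:expand} gives $\|\hat Y-\hat Y'\|=O(N^3\xi)$. This is negligible, contradicting~\eqref{eq:gap}.
\end{proof}

\begin{theorem}[Transfer]\label{thm:transfer}
Let $A_1,\ldots,A_c$ be acceptance operators of query circuits for the same forest and input registers. Let $c$ and the real numbers $\alpha_1,\ldots,\alpha_c,\beta$ be constants. Then
\[
\sum_j\alpha_jA_j^{\id}\le\beta I\qquad\Longrightarrow\qquad\sum_j\alpha_jA_j\le(\beta+\negl)I\;.
\]
\end{theorem}

\begin{proof}
Choose $j$ with probability proportional to $|\alpha_j|$, run circuit $j$, and negate its output if $\alpha_j<0$. This is a query circuit. Its acceptance operator $A$ is an increasing affine function of $\sum_j\alpha_jA_j$, and the function is the same in both worlds. It therefore suffices to prove $\|A\|\le\|A^{\id}\|+\negl$.

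Let $\mathcal A$ be a set of internal nodes that is closed under taking parents. Hybrid $\mathcal A$ has the workspace, the registers $\reg K_v\reg F_v$ for $v\in\mathcal A$, and the registers $\reg K_v$ of the roots and of the children of nodes in $\mathcal A$. Its opening maps apply $\bra\omega$ at nodes in $\mathcal A$ and $V^\dagger$ at the other nodes. The empty set gives the real world, and the set of all internal nodes gives the ideal world. In every hybrid a query can be implemented efficiently using $\Com$.

Let $v\notin\mathcal A$ be an internal node all of whose ancestors are in $\mathcal A$. We compare hybrids $\mathcal A$ and $\mathcal A\cup\{v\}$. Set $\reg K=\reg K_v$, $\reg D=\reg D_v$, $\reg F=\reg F_v$ and $\reg M=\reg K_{v0}\reg K_{v1}$, and let $\reg R$ contain everything else.

Workspace gates, and queries with $v\notin\pth(\mathcal I)$, are the same efficient unitaries on $\reg{DR}$ in both hybrids. Now suppose $v\in\pth(\mathcal I)$. The factors of $\cO_{\mathcal I}$ at the ancestors of $v$ are bras on other registers, so the factor at $v$ can be applied first. Thus $\cO_{\mathcal I}=\cO^*V^\dagger$ in the first hybrid and $\cO_{\mathcal I}=\cO^*V'^\dagger$ in the second, for the same map $\cO^*$ on $\reg{MR}$. The query is then a call with unitary $I+\cO^{*\dagger}(O-I)\cO^*$, made with $V$ and with $V'$ respectively.

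By Lemma~\ref{lem:single}, the norm of the acceptance operator decreases at most negligibly from one hybrid to the next. Adding the polynomially many nodes one at a time completes the proof.
\end{proof}

\section{Extraction by Conservation of Energy}\label{sec:extract}

Fix a basis $W$ and a forest of two trees, each with $q=2^m\le\poly(\lambda)$ leaves. Let $u_i$ be the $\F_q$-valued observable that measures the first $m$ qubits of leaf $i$ of each tree in basis $W$ and adds the two results. Let $\Pi_{i,a}$ be its projector for the value $a$.

A query circuit \emph{reads only $u$} if it acts on the leaves only by controlling on the projectors $\Pi_{i,a}$. In the ideal world such a circuit is block diagonal with respect to the value $u\in\F_q^q$ of these commuting observables.

Let $\cO_i$ open leaf $i$ of both trees, and let $U_1,\ldots,U_q$ be efficient unitaries on the workspace. Define
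\begin{equation}\label{eq:G}
B_{i,a}=U_i^\dagger\cO_i^\dagger\Pi_{i,a}\cO_iU_i\;,\qquad B_i=\sum_aB_{i,a}\;,\qquad G=\E_i\,(I-B_i)\;.
\end{equation}
The expectation of $G$ is the probability that a prover using the $U_i$ fails to open a random position. Throughout the rest of the paper, $\delta=1/32$.

\begin{lemma}\label{lem:extract}
There is a query circuit that reads only $u$ and outputs a string $\tilde u\in\F_q^q$ with the following property. In the ideal world, for every state in the block $u$,
\[
\Pr[\mathrm{dist}(\tilde u,u)>\delta q]\le128\,\langle G^{\id}\rangle+\frac1{32}\;.
\]
\end{lemma}

\begin{proof}
{\bf Part I: the extractor.}
Let $T=2^{15}q$ and $\Theta=2^{15}T$. Let $\reg T$ be a register with basis $\F_q\cup\{\bot\}$, and put
\[
J_i=\sum_aB_{i,a}\otimes\big(\ket a\bra\bot+\ket\bot\bra a\big)_{\reg T}\;,\qquad\text{so that }\|J_i\|\le1\;.
\]
Repeat the following step $T$ times. Choose $i$ uniformly, take a fresh $\reg T$ in state $\ket\bot$, apply $\exp(-\tfrac{\mathrm i}2(\Theta G+J_i))$, and measure $\reg T$. If the outcome is $a\ne\bot$, record $\tilde u_i=a$. At the end set the unrecorded coordinates to $0$.

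Each of $e^{-\mathrm i\theta B_i}$ and $e^{-\mathrm i\theta J_i}$ is a query that reads only $u$, conjugated by $U_i$. The Trotter formula, whose error depends only on the norms of the terms, gives a query circuit that simulates the whole procedure to within total variation distance $1/64$. We analyze the exact procedure in the block $u$ of the ideal world and omit the superscript $\id$. In that block $B_{i,a}=0$ for $a\ne u_i$, so every recorded value is correct.

{\bf Part II: the prover is not degraded.}
The evolution conserves $\Theta G+J_i$, so it changes $\langle G\rangle$ by at most $2/\Theta$. Measuring $\reg T$ does not change the average of $\langle G\rangle$. Hence the average $g_j$ of $\langle G\rangle$ after $j\le T$ steps satisfies $g_j\le g_0+2T/\Theta$.

{\bf Part III: progress.}
Define
\[
\tilde B_i=2\int_0^{1/2}e^{\mathrm is\Theta G}B_ie^{-\mathrm is\Theta G}\,ds\;.
\]
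Then $0\le\tilde B_i\le I$ and $\E_i(I-\tilde B_i)=G$. By the first-order Dyson expansion in $J_i$, the Kraus operator for the outcome $u_i$ is
\[
K_i=e^{-\mathrm i\Theta G/2}\big(-\tfrac{\mathrm i}2\tilde B_i+\Xi_i\big)\;,\qquad\|\Xi_i\|\le\tfrac12\big(\tfrac12\big)^2=\tfrac18\;.
\]
Using $\tilde B_i^2\ge2\tilde B_i-I$, we get
\[
K_i^\dagger K_i\ \ge\ \tfrac14\tilde B_i^2-\tfrac18I\ \ge\ \tfrac18I-\tfrac12(I-\tilde B_i)\;.
\]
So if a fraction $\mu$ of the coordinates is unrecorded, the next step records a new one with probability at least $\mu/8-\langle G\rangle/2$.

Let $\mu_j$ be the expected unrecorded fraction after $j$ steps. It is non-increasing in $j$, and $q(\mu_{j-1}-\mu_j)\ge\mu_{j-1}/8-g_{j-1}/2$. Summing over $j$ gives $q\ge T(\mu_T/8-g_0/2-T/\Theta)$, that is,
\[
\mu_T\le4g_0+\frac{8T}\Theta+\frac{8q}T=4g_0+2^{-11}\;.
\]
By Markov's inequality, more than $\delta q$ coordinates are unrecorded with probability at most $128g_0+1/64$. Adding the simulation error proves the lemma.
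\end{proof}

\section{A Five-Message Argument}\label{sec:five}

\subsection{Setup}

Take $S_X,S_Z$ from Lemma~\ref{lem:two}. Choose $q=2^m=\poly(|x|,\lambda)$ larger than $2\ell$, $2|x|$, $\lambda$ and the time needed to decide these sets. For large $\lambda$ we have $m\le\lambda\le\kappa$, so a symbol fits in a leaf. We use the code of Section~\ref{sec:rs}, and extend $S_X,S_Z$ by ignoring the surplus logical qubits.

Let $\hat x\in C$ be the evaluation of the polynomial whose coefficients are the bits of $x$. For $u\in\F_q^q$, let $h(u)$ replace each symbol by its $q$ inner products with the vectors of $\F_2^m$. We apply Theorem~\ref{thm:pcpp}, with $\delta'=\delta/4$, to the following pair language. The explicit input consists of $W$, $|x|$, $\lambda$, $m$ and the program that decides $S_W$ within $q$ steps. The implicit input must have the form $h(w)h(\hat x)$, where $w\in C$ and $\Phi_W(w)\in S_W$ for the instance $x$. This is one polynomial-time language, independent of the $\QMA$ problem.

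Two strings $h(u)h(\hat x)$ and $h(w)h(\hat x')$ at relative distance at most $\delta/4$ come from strings that differ in at most $\delta q$ symbols. This forces $x'=x$. Consequently:
\begin{equation}\label{eq:pcpp}
\text{if }u\notin\Good_W(\delta),\text{ every proof for }h(u)h(\hat x)\text{ is accepted with probability at most }1/2\;.
\end{equation}

\subsection{Actions of the honest prover}

\begin{mdframed}
\begin{definition}[Five-message argument, honest prover]\label{def:hp5}~
\begin{itemize}
\item Prepare the state of Lemma~\ref{lem:two} and apply $\mathrm{Enc}$. Split each qubit into four shares by
\[
\ket b\mapsto\frac1{\sqrt2}\sum_{g\in\F_2}\ket{g+b}_0\ket{g+b}_X\ket g_Z\ket g_P\;.
\]
Commit to each of the shares $0,X,Z$ in its own tree, with one symbol per leaf. Send the roots $\reg K^0,\reg K^X,\reg K^Z$.
\item When asked to open a set $\mathcal I$ of leaves, send $(\reg D_v)_{v\in\pth(\mathcal I)}$.
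\item On receiving $W$ and the root $\reg K^{W'}$, undo tree $W'$. Measure shares $W'$ and $P$ in basis $W$, and add the outcomes to obtain $w$. Compute a PCPP $\pi$ for $h(w)h(\hat x)$. Commit to it in a fourth tree, with one bit per leaf, and send the root $\reg K^\pi$.
\end{itemize}
\end{definition}
\end{mdframed}

\subsection{Actions of the verifier}

\begin{mdframed}
\begin{definition}[Five-message argument, verifier]\label{def:v5}
Receive $\reg K^0,\reg K^X,\reg K^Z$. Choose $W$ and one of the following two tests uniformly at random, and announce both choices.
\begin{itemize}
\item \textnormal{Opening test.} Send a uniform $i\in[q]$. Accept if the prover validly opens leaf $i$ of trees $0$ and $W$.
\item \textnormal{Proof test.} Return $\reg K^{W'}$ and receive $\reg K^\pi$. Send coins $\rho$ for the PCPP verifier. The prover opens the leaves of trees $0$, $W$ and $\pi$ that are needed to answer the queries determined by $\rho$. Answer queries to the first half of the implicit input by measuring the observables $u_i$ of Section~\ref{sec:extract} on trees $0$ and $W$. Answer queries to the second half by computing from $x$, and queries to the proof by measuring leaves of tree $\pi$. Accept if all openings are valid and the PCPP verifier accepts.
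\end{itemize}
\end{definition}
\end{mdframed}

\subsection{Main results}

\begin{lemma}\label{lem:five}
On YES instances the honest prover is rejected with probability at most $2^{-\lambda}$. On NO instances every efficient prover is rejected with probability at least $2^{-12}$.
\end{lemma}

\begin{proof}
{\bf Completeness:}
All honest openings are valid. The four shares satisfy~\eqref{eq:bs}. Hence $w$ is the outcome of measuring the encoded witness in basis $W$, and the verifier's values $u_i$ equal $w_i$. By Lemma~\ref{lem:two}, $\Phi_W(w)\in S_W$ except with probability $2^{-\lambda}$, and in that case the PCPP verifier accepts.

\medskip
{\bf Soundness:}
After its first message the prover holds a register $\reg P$. We may assume that $\reg P$ contains $\reg K^\pi$ and all the $\reg D_v$, and that the prover acts unitarily. In the opening test it applies $U_{W,i}$ to $\reg P$. In the proof test it applies $U_W$ to $\reg K^{W'}\reg P$ and gives up $\reg K^\pi$, and later applies $U_{W,\rho}$ to what remains.

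Let $G_W$ and $R_W$ be the rejection operators of the two tests, acting on $\reg K^0\reg K^X\reg K^Z\reg P$. Here $G_W$ is the operator~\eqref{eq:G} for the unitaries $U_{W,i}$. The verifier rejects with probability $\frac14\sum_W\langle G_W+R_W\rangle$.

Let $\Bad_W$ be the acceptance operator of the circuit that runs the extractor of Lemma~\ref{lem:extract} on trees $0$ and $W$, and accepts if $\tilde u\notin\Good_W(2\delta)$. This condition can be checked efficiently by decoding $C$.

\emph{Step 1: a successful prover yields a good string.}
Fix $W$, and consider the forest consisting of trees $0$ and $W$ only. The roots $\reg K^{W'}$ and $\reg K^\pi$ are then part of the workspace. There are polynomially many values of $\rho$, so $G_W$, $R_W$ and $\Bad_W$ all come from query circuits that read only $u$. We claim that
\begin{equation}\label{eq:step1}
\Bad_W^{\id}\le128\,G_W^{\id}+3R_W^{\id}+\tfrac1{32}I\;.
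\end{equation}
It suffices to check this in each block $u$. If $u\in\Good_W(\delta)$, then $\tilde u\notin\Good_W(2\delta)$ implies $\mathrm{dist}(\tilde u,u)>\delta q$, and Lemma~\ref{lem:extract} applies.

Suppose $u\notin\Good_W(\delta)$. In this block the values $u_i$ are constants. Omitting the validity checks on trees $0$ and $W$ can only help the prover, so $I-R_W^{\id}\le U_W^\dagger A_uU_W$. Here $A_u$ is the acceptance operator of the following circuit: choose $\rho$, apply $U_{W,\rho}$, open the required leaves of tree $\pi$, and run the PCPP verifier on the hard-wired input $h(u)h(\hat x)$.

This is a query circuit for tree $\pi$. In its own ideal world it is block diagonal in the computational basis of the leaves, and each block fixes a proof. By~\eqref{eq:pcpp}, $A_u^{\id}\le I/2$. Theorem~\ref{thm:transfer} gives $A_u\le(1/2+\negl)I$. Thus $3R_W^{\id}\ge I$ in the block, and~\eqref{eq:step1} follows.

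\emph{Step 2: the two strings cannot both be good.}
Now consider the forest consisting of trees $0$, $X$ and $Z$. The circuits for $G_W$ and $\Bad_W$ do not touch $\reg K^{W'}$, so they are query circuits for this forest too. In its ideal world, let $\Lambda_W$ project onto the blocks in which the string $u$ read in basis $W$ from trees $0$ and $W$ lies in $\Good_W(3\delta)$. If $u\notin\Good_W(3\delta)$ and $\mathrm{dist}(\tilde u,u)\le\delta q$, then $\tilde u\notin\Good_W(2\delta)$. Lemma~\ref{lem:extract} therefore gives
\[
I-\Lambda_W\le\Bad_W^{\id}+128\,G_W^{\id}+\tfrac1{32}I\;.
\]
The bits of the two strings are the values of $Z_0Z_Z$ and of $X_0X_X$ at the $mq$ qubit positions. These operators anticommute at equal positions and commute otherwise. They are thus unitarily equivalent to the Pauli operators of $mq$ qubits, tensored with an identity. Since $3\delta<1/8$, Lemmas~\ref{lem:css} and~\ref{lem:two} yield $\|\Lambda_X+\Lambda_Z\|\le1+\|\Lambda_X\Lambda_Z\|\le3/2$. Hence
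\begin{equation}\label{eq:step2}
\sum_W\big(\Bad_W^{\id}+128\,G_W^{\id}\big)\ge\big(\tfrac12-\tfrac2{32}\big)I\;.
\end{equation}

\emph{Step 3: conclusion.}
Apply Theorem~\ref{thm:transfer} to~\eqref{eq:step1} for each $W$ and to~\eqref{eq:step2}, each with its own forest. The real operators do not depend on the choice of forest, so the three resulting inequalities can be combined:
\[
\sum_W\big(256\,G_W+3R_W\big)\ge\big(\tfrac12-\tfrac4{32}-\negl\big)I\ge\tfrac14I\;.
\]
The rejection probability is therefore at least $\frac14\cdot\frac1{256}\cdot\frac14=2^{-12}$.
\end{proof}

\section{Three Messages and Single-Qubit Measurements}\label{sec:three}

\subsection{Setup}\label{sec:normal}

We first put the verifier of Definition~\ref{def:v5} in a normal form.

\paragraph{Deferring measurements.} Let the verifier act on a register $\reg V$, initially zero, using NOT, CNOT, Toffoli and Hadamard gates. Coins are qubits in state $\ket+$, of which the prover is sent copies. Messages are padded to a common length, and coin-dependent choices of registers are made by controlled swaps. At the end, $\reg V$ is measured in the computational basis and a classical predicate is evaluated on the qubits that were not sent away.

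The PCPP is non-adaptive, so the computation of symbols of $\hat x$ can be left to this predicate, which takes time $|x|$ times a fixed polynomial. The rest of the circuit depends on $x$ only through $|x|$. Its size is a fixed polynomial in $\lambda$, because the trees have depth $O(\log q)$ and $\log q\le\lambda$.

\paragraph{Communicating through one qubit.} Let $\reg M$ now denote one qubit belonging to the prover. To receive into a fresh qubit $v$, the verifier applies a CNOT from $\reg M$ to $v$ and then one from $v$ to $\reg M$. To send $v$, it applies the same gates in the opposite order and never uses $v$ again. The prover may act on $\reg M$ and its private register between any two gates.

The honest prover can exchange qubits in this way. A dishonest prover gains nothing, since a prover in the original protocol could apply both CNOTs itself, before sending $v$ or after receiving it.

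\paragraph{Removing Hadamard gates.} Move all Hadamard gates to the end of the circuit. Each remaining gate is thereby conjugated by Hadamards on some of its qubits in $\reg V$. We obtain gates $g_1,\ldots,g_L$ on $\reg{VM}$, followed by a measurement of each qubit of $\reg V$ in a prescribed basis, $X$ or $Z$. Each $g_j$ is a Hermitian unitary that is diagonal in a product of $X$ and $Z$ bases. We pad with identities so that $L\ge2$ is a power of two.

\medskip
A prover is now an initial state on $\reg{MP}$ and unitaries $y_1,\ldots,y_L$ on $\reg{MP}$. The state after $t$ steps is $\ket{\psi_t}=g_ty_t\ket{\psi_{t-1}}$, and Lemma~\ref{lem:five} continues to hold. Write $\hat t=1^t0^{L-t}$.

\subsection{Actions of the honest prover}

\begin{mdframed}
\begin{definition}[History test, honest prover]~
\begin{itemize}
\item Using the purified prover of Definition~\ref{def:hp5}, prepare
\[
\frac1{\sqrt{L+1}}\sum_{t=0}^L\ket{\hat t}_{\reg C}\ket t_{\reg C'}\ket{\psi_t}_{\reg{VMP}}\ket0_{\reg B}\;,
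\]
where $\reg B$ is one qubit. Send $\reg C$ and $\reg V$.
\item On challenge $j\in[L]$, apply $y_j$ controlled on $\reg C'$ being $j-1$. Then exchange $\ket j_{\reg C'}\ket0_{\reg B}$ with $\ket{j-1}_{\reg C'}\ket1_{\reg B}$. Send $\reg M$ and $\reg B$.
\end{itemize}
\end{definition}
\end{mdframed}

\subsection{Actions of the verifier}

\begin{mdframed}
\begin{definition}[History test, verifier]\label{def:v3}
Privately choose a uniform $j^*\in\{0,\ldots,L+1\}$. Receive $\reg{CV}$, send a uniform $j\in[L]$, and receive $\reg{MB}$. Measure each qubit on arrival, in the $Z$ basis unless stated otherwise.
\begin{itemize}
\item If $j^*=0$, reject if $\reg C$ is not of the form $\hat t$, or if $\reg C$ reads $\hat0$ and $\reg V$ is nonzero.
\item If $j^*=L+1$, measure $\reg V$ in the prescribed final bases. Reject if $\reg C$ reads $\hat L$ and the final predicate fails.
\item Otherwise, measure $\reg C_{j^*}$ and $\reg B$ in the $X$ basis, and the qubits of $g_{j^*}$ in its product eigenbasis. Reject if $j=j^*$, the other qubits of $\reg C$ agree with $\hat\jmath$, and the observed value of $X_{\reg C_j}X_{\reg B}\,g_j$ is $-1$.
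\end{itemize}
Accept in all other cases.
\end{definition}
\end{mdframed}

\subsection{Main results}

\begin{lemma}\label{lem:three}
In the history test, the honest prover is rejected with probability at most $2^{-\lambda}$ on YES instances. On NO instances every efficient prover is rejected with probability at least $\gamma=2^{-22}L^{-5}$.
\end{lemma}

\begin{proof}
{\bf Completeness:}
The test $j^*=0$ always passes, and the test $j^*=L+1$ fails with probability at most $2^{-\lambda}$. On challenge $j$, the part of the honest state in which the other clock qubits agree with $\hat\jmath$ has the form $\ket{00}_{\reg C_j\reg B}\ket\phi+\ket{11}_{\reg C_j\reg B}\,g_j\ket\phi$. This is a $+1$ eigenvector of $X_{\reg C_j}X_{\reg B}\,g_j$.

\medskip
{\bf Soundness:}
Let the prover have initial state $\Psi$ and apply $U_j$ to $\reg{MBP}$ on challenge $j$. Suppose it is rejected with probability less than $\gamma$. Conditioned on any value of $j^*$, and on $j=j^*$ when $j^*\in[L]$, it is then rejected with probability at most $\eps=2L^2\gamma$.

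Put $\Psi_t=\bra{\hat t}_{\reg C}\Psi$. The rejection probability when $j=j^*$ equals $\frac12\|U_j\Psi_j-X_{\reg B}\,g_jU_j\Psi_{j-1}\|^2$. Therefore, with $Q_j=U_j^\dagger X_{\reg B}\,g_jU_j$,
\[
\|\Psi_j-Q_j\Psi_{j-1}\|\le\sqrt{2\eps}\;.
\]
Let $\Psi^\circ$ be the component of $\Psi_0$ in which $\reg V$ is zero. The test $j^*=0$ gives $\|\Psi_0-\Psi^\circ\|\le\sqrt\eps$ and $\sum_t\|\Psi_t\|^2\ge1-\eps$. Let $\Pi_{\rm rej}$ project onto failure of the final predicate. The test $j^*=L+1$ gives $\|\Pi_{\rm rej}\Psi_L\|\le\sqrt\eps$. With $\xi=4L\sqrt\eps\le2^{-8}L^{-1/2}$, the triangle inequality yields
\[
\|\Psi_t-Q_t\cdots Q_1\Psi^\circ\|\le\xi\quad\text{for all }t\;,\qquad\|\Pi_{\rm rej}Q_L\cdots Q_1\Psi^\circ\|\le\xi\;.
\]
Some $t$ has $\|\Psi_t\|\ge1/(2\sqrt L)$, so $\|\Psi^\circ\|\ge0.49/\sqrt L$.

The product $Q_L\cdots Q_1$ interleaves $g_1,\ldots,g_L$ with efficient unitaries on $\reg{MBP}$. Together with the initial state $\Psi^\circ/\|\Psi^\circ\|$, it defines an efficient prover for the protocol of Section~\ref{sec:normal}. That prover is rejected with probability at most $(2^{-8}/0.49)^2<2^{-12}$, contradicting Lemma~\ref{lem:five}.
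\end{proof}

\section{Succinct Arguments for QMA}\label{sec:final}

\begin{theorem}\label{thm:main}
If succinct commitments exist, in particular if quantum-secure one-way functions exist, then every problem in $\QMA$ has a three-message succinct argument with a measurement-only verifier.
\end{theorem}

\begin{proof}
Run $k=\lambda/\gamma$ independent copies of the history test in parallel, and accept if all of them accept.

\medskip
{\bf Rounds and verifier:}
There are three messages. The verifier's message is uniform in $[L]^k$, and its bases are determined by the private indices $j^*$.

\medskip
{\bf Communication and time:}
The numbers $L$ and $k$, and the size of $\reg V$, are bounded by fixed polynomials. Each copy evaluates the final predicate at most once.

\medskip
{\bf Completeness:}
The error is at most $k2^{-\lambda}$.

\medskip
{\bf Soundness:}
We follow~\cite{BQSY24}. Suppose an efficient prover is accepted on a NO instance with probability $\eps\ge1/\poly(\lambda)$. Let $U$ be its response unitary, controlled on the challenges. Let $\Pi_c$ be the acceptance projector of copy $c$, with the verifier's private choices purified in ancillas.

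For $0\le c\le k$ and $\sigma\in[L]^{k-c}$, define a contraction $T_{c,\sigma}$ as follows. Prepare the first $c$ challenges in uniform superposition, set the others to $\sigma$, apply $U$, and apply $\Pi_1\cdots\Pi_c$. Let $p_c=\max_\sigma\|T_{c,\sigma}\|^2$. Then $p_0=1$ and $p_k\ge\eps$. Also $p_c\le p_{c-1}$, because
\[
T_{c,\sigma}^\dagger T_{c,\sigma}\le\E_j\,T_{c-1,(j,\sigma)}^\dagger T_{c-1,(j,\sigma)}\;.
\]
So some $c$ has $p_c\ge\eps^{1/k}p_{c-1}$ and $p_{c-1}\ge\eps$. Fix $\sigma$ and a unit vector $\psi$ with $\|T_{c,\sigma}\psi\|^2=p_c$.

We build a prover for one copy. It starts in state $\psi$ and sends the first message of copy $c$. The contraction $T_{c-1,(j,\sigma)}$ does not act on that message and has norm at most $\sqrt{p_{c-1}}$. On challenge $j$, the prover applies the circuit of Fact~\ref{fact:sva} for this contraction, with $\beta=\sqrt{p_{c-1}}$ and $\eta=\gamma/8$. It then sends the response of copy $c$. This prover is efficient. Counting only the branch in which the ancillas of that circuit end at zero, it is accepted with probability at least
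\[
\Big((1-\eta)\sqrt{p_c/p_{c-1}}-\eta\Big)^2\ \ge\ \eps^{1/k}-4\eta\ \ge\ 1-\frac{\gamma\ln(1/\eps)}\lambda-\frac\gamma2\ >\ 1-\gamma\;.
\]
This contradicts Lemma~\ref{lem:three}.
\end{proof}

\begin{theorem}\label{thm:bb84}
If succinct commitments exist, then every problem in $\QMA$ has an adaptively sound succinct argument that consists of a BB84 set-up and three classical messages, the second of which is uniformly random.
\end{theorem}

\begin{proof}
The verifier of Theorem~\ref{thm:main} samples its bases. For each qubit that it would receive, it sends a state encoding a uniform bit $z$ in the corresponding basis. Instead of sending a qubit, the prover performs a Bell measurement on it and the corresponding set-up qubit, and reports the teleportation correction $X^aZ^b$. The verifier takes $z+a$ as its outcome if the basis is $Z$, and $z+b$ if the basis is $X$.

The set-up has the same effect as sending halves of EPR pairs and measuring the other halves. Those measurements commute with the prover's actions and can be postponed. The verifier is then applying the reported corrections to its halves and running the test of Theorem~\ref{thm:main} on them. Completeness follows.

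For soundness, a prover against Theorem~\ref{thm:main} can create the EPR pairs, run the given prover, apply the reported corrections and send the corrected halves. If $x$ is chosen together with the first message, condition on its value. The conditional state is a permitted initial state, and the soundness bound is uniform over NO instances.
\end{proof}

For the last theorem we use two known results on the QROM. In this model all parties have quantum access to a uniformly random function, and the prover's initial state is independent of that function.

\begin{fact}[\cite{CGLQ20,Liu23}]\label{fact:prg}
Consider a random function from $\{0,1\}^\lambda$ to $\{0,1\}^{4\lambda}$. An algorithm with $T$ queries to it, and $S$ qubits of advice depending on it, distinguishes its value at a random point from a uniform string with expected advantage at most $\poly(S,T,\lambda)\,2^{-\Omega(\lambda)}$.
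\end{fact}

\begin{fact}[Measure and reprogram, \cite{DFM20}]\label{fact:fs}
Let an algorithm make $T$ queries to a random function $\mathcal H$ and output $(a,z)$. There is a two-stage algorithm that runs it once as a black box, with polynomial overhead, outputs $a$, receives a uniform $r$ and then outputs $z$, with the following property. For every predicate, $(a,r,z)$ satisfies the predicate with probability at least $(2T+1)^{-2}$ times the probability that $(a,\mathcal H(a),z)$ satisfies it in the original execution.
\end{fact}

\begin{theorem}\label{thm:qrom}
In the QROM, every problem in $\QMA$ has a succinct argument that consists of a BB84 set-up and one classical message. It is adaptively sound against all polynomial-size provers, with no computational assumption.
\end{theorem}

\begin{proof}
Split the oracle into a function $\mathcal G:\{0,1\}^\lambda\to\{0,1\}^{4\lambda}$ and an independent remainder $\mathcal H$. Use the commitment~\eqref{eq:prg} with $\mathcal G$ as the generator.

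For a small constant $c>0$, call $\mathcal G$ \emph{secure} if no oracle circuit of size $2^{c\lambda}$, with any initial state, distinguishes its output from uniform with advantage $2^{-c\lambda}$. The best circuit and its initial state can be given as advice. By Fact~\ref{fact:prg} and Markov's inequality, $\mathcal G$ is secure except with probability $2^{-\Omega(\lambda)}$.

Fix a secure $\mathcal G$ for each $\lambda$, and allow all circuits to query it. The preceding proofs use $\Com$ and the prover only as subcircuits, and the PCPP statement does not involve $\Com$. The only step to revisit is the normal form of Section~\ref{sec:normal}, which now contains gates $\ket{k,y}\mapsto\ket{k,y+\mathcal G(k)}$. Such a gate is a Hermitian unitary. It is diagonal when the first register is in the $Z$ basis and the second is in the $X$ basis. On outcomes $(k,z)$ its eigenvalue is $(-1)^{z\cdot\mathcal G(k)}$, which the verifier computes with one classical query. So Theorem~\ref{thm:bb84} holds relative to $\mathcal G$. Choosing the worst secure $\mathcal G$ for each $\lambda$ shows that one negligible bound serves for all of them.

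Finally, derive the challenge as $\mathcal H(x,a)$, where $a$ is the prover's first classical message, and let the prover send both of its messages at once. Completeness and succinctness are preserved. Apply Fact~\ref{fact:fs} for each value of the verifier's set-up secret, with the predicate that $x$ is a NO instance and the verifier accepts. The two-stage algorithm does not depend on that secret. It is therefore an efficient adaptive prover against Theorem~\ref{thm:bb84}, whose success probability is smaller by at most a polynomial factor. Hence the original success probability is negligible.
\end{proof}

\end{document}
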